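\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\proof}{\noindent{\bf Proof:\ }}
\newcommand{\QED}{\mbox{}\hfill$\Box$\medskip}

\begin{document}

\title{Existence and amplification of Kerr--Dold vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kerr--Dold vortices are steady rows of counter-rotating vortices in a
plane stagnation-point flow. They were computed numerically in 1994. We
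prove that they exist as solutions of the three-dimensional
Navier--Stokes equations, with any prescribed peak vorticity, exactly
when the strain Reynolds number $Re$ based on their spacing exceeds
$\pi^2$. For large $Re$ we construct solutions with prescribed upstream
vorticity that concentrate into Burgers vortices, and we determine their
circulation to leading order. It grows like $\exp(Re/16)$. As a
consequence, a fixed and arbitrarily weak upstream disturbance sustains
infinitely many steady states of unbounded strength, and
mirror-symmetric inflow into a wide slot sustains a vortex of either
sign.
\end{abstract}

\section{Introduction}\label{intro}

Where two streams meet head-on, vorticity aligned with the outflow is
stretched and often gathers into tubes. Rows of such tubes, with
alternating signs, are seen in the braids of mixing layers \cite{LC,Neu}
and in the four-roll mill \cite{ADC}. In a cross-slot a single tube
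appears, although nothing in the inflow selects its sense of rotation
\cite{Haward}. The classical model of a stretched tube is the Burgers
vortex \cite{Burgers}, which is isolated and keeps its circulation for
ever. In an alternating row, neighbouring vortices cancel each other by
diffusion, and a steady state must be fed from upstream. One would like
to know whether such a balance is possible, and how strong a vortex a
given supply can maintain.

Kerr and Dold \cite{KD} found steady rows of this kind in the plane
stagnation-point flow, by solving a truncated Fourier system
numerically. They obtained a family with two parameters, the strain rate
and the intensity of the vortices, and examined the limits in which
these are large. Kerr \cite{Kerr} later clarified the role of the
incoming vorticity and computed further families; see also \cite{Raj}.
The collapse of a strained vortex layer into round vortices had been
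described, numerically and formally, by Lin and Corcos \cite{LC} and by
Neu \cite{Neu}. The rigorous theory, surveyed in \cite{GM}, deals with a
single vortex in a strain that compresses both transverse directions.
After the formal analysis of Moffatt, Kida and Ohkitani \cite{MKO}, such
vortices were constructed for all circulations by Gallay and Wayne
\cite{GW} when the strain is nearly axisymmetric, and by Maekawa
\cite{Maekawa} in general. These results exclude the plane strain, and
they involve no supply or loss of vorticity. To our knowledge, the
existence of Kerr--Dold vortices has not been proved.

In this paper we give a proof, for the full range of strain rates and
for all intensities. At large Reynolds numbers we also solve the problem
with prescribed upstream vorticity, and we find an explicit relation
between this datum and the circulation of the vortices. The
amplification turns out to be exponentially large.

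To be specific, we consider steady flows in $\R^3$, with kinematic
viscosity $\nu$, of the form
\[
  \mathbf{U}(x,y,z) \,=\, (0,-\gamma y,\gamma z) + (u(x,y),v(x,y),0)~,
  \qquad \gamma>0~.
\]
We measure lengths in units of $(\nu/\gamma)^{1/2}$ and times in units
of $1/\gamma$. The Navier--Stokes equations are then equivalent to
\begin{equation}\label{NS}
  \uu\cdot\nabla\omega = \Delta\omega + \partial_y(y\omega)~,\qquad
  \uu=(u,v)=(\psi_y,-\psi_x)~,\qquad -\Delta\psi=\omega~.
\end{equation}
An alternating row with spacing $L$ is a solution that is odd and
$2L$-periodic in $x$. Equivalently, we solve \eqref{NS} in a strip with
free-slip walls:
\begin{equation}\label{BC}
  S=(0,L)\times\R~,\qquad \omega=\psi=0\quad\hbox{on }\partial S~.
\end{equation}
The strain Reynolds number is $Re=L^2$. By a solution we mean a smooth
and bounded pair $(\omega,\psi)$. A function $f$ on $S$ is called
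{\em symmetric} if $f(L-x,-y)=f(x,y)$. The incoming vorticity is
prescribed by
\begin{equation}\label{up}
  \omega(x,y) = a\,y^{-\beta}\sin\kappa x + O(y^{-\beta-1})
  \quad\hbox{as } y\to+\infty~,
\end{equation}
where $a\in\R$, $n\ge1$ is an integer, and
\[
  \kappa=\frac{n\pi}{L}<1~,\qquad \beta=1-\kappa^2~.
\]
The exponent $\beta$ is dictated by the linear part of \eqref{NS}. The
vortices of Kerr and Dold correspond to $n=1$.

\begin{theorem}\label{thm1}
If $L>\pi$, then for every $\omega_{\max}>0$ the problem \eqref{NS},
\eqref{BC} has a symmetric solution which is positive in $S$, has
maximum $\omega_{\max}$, and satisfies \eqref{up} with $n=1$ and some
$a>0$. If $L\le\pi$, every solution such that $\omega\to0$ as
$|y|\to\infty$ vanishes identically.
\end{theorem}

In our main result the amplitude $a$ is given, and $n$ is arbitrary. Let
$r$ be the distance to the centre $p_0=(L/2,0)$ of the strip, and let
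$G=(4\pi)^{-1}e^{-r^2/4}$ be the Burgers vortex of unit circulation
located at $p_0$.

\begin{theorem}\label{thm2}
For every $\epsilon\in(0,1/8)$ there exists $L_0$ with the following
property. Assume that
\[
  L\ge L_0~,\qquad \kappa=\frac{n\pi}{L}\le1-\epsilon~,\qquad
  e^{-(1/8-\epsilon)L^2}\le(-1)^{n+1}a\le\frac1\epsilon~,
\]
and define $\Gamma_*>0$ by
\begin{equation}\label{law}
  \Gamma_*^2 \,=\, \frac{8\pi|a|L}{\kappa}
  \left(\frac{L\,(L^2+8\log|a|)}{16\pi}\right)^{1+\kappa^2} e^{L^2/8}~.
\end{equation}
Then \eqref{NS}, \eqref{BC}, \eqref{up} has a symmetric solution such
that $\sup_S|\omega/\Gamma_*-G|\le\epsilon$.
\end{theorem}

Each cell thus contains a round Burgers vortex, whose circulation is
$|a|^{1/2}e^{Re/16}$ up to a power of $Re$. Even an exponentially small
supply maintains exponentially strong vortices. Because the theorem is
uniform in $n$, we may also keep the upstream data fixed and let the
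spacing grow.

\begin{corollary}\label{cor}~\\
i) Let $0<\kappa<1$ and $a\ne0$. For all large odd $n$, equation
\eqref{NS} has a solution $\omega_n$ on $\R^2$, with period
$2n\pi/\kappa$ in $x$, such that
\[
  \omega_n=a|y|^{-\beta}\sin\kappa x+O(|y|^{-\beta-1})\quad
  (|y|\to\infty)~,\qquad
  \lim_{n\to\infty}\frac{\log\|\omega_n\|_\infty}{n^2}
  =\frac{\pi^2}{16\kappa^2}~.
\]
ii) Let $n=2$, $a<0$, and let $L$ be large. Then \eqref{NS}, \eqref{BC}
has two solutions, close to $\Gamma_*G$ and to $-\Gamma_*G$ in the sense
of Theorem~\ref{thm2}, with the same upstream vorticity
$a\,{\rm sgn}(y)|y|^{-\beta}\sin\kappa x$.
\end{corollary}

For i), apply Theorem~\ref{thm2} with $L=n\pi/\kappa$ and amplitude
$|a|$, and translate by $\pi/\kappa$ if $a<0$. In ii), the equation and
the data are invariant under both mirror reflections
$\omega\mapsto-\omega(L-x,y)$ and $\omega\mapsto-\omega(x,-y)$, and
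either of them reverses the vortex. These data describe two opposed
streams that are slightly faster in the middle of the slot. So ii) is an
exact instance of swirl generation by symmetry breaking
\cite{SH,Haward}.

Both theorems are proved with Schauder's fixed point theorem. We freeze
the velocity $\uu$ in \eqref{NS} and solve the resulting linear equation
with the condition \eqref{up}. This is done in Section~\ref{linear}, and
Theorem~\ref{thm1} follows in Section~\ref{existence}. For
Theorem~\ref{thm2} the frozen velocity is exponentially large, and we
rely on the fact that $\uu\cdot\nabla$ is skew-symmetric and annihilates
every function of $\psi$. In Section~\ref{core} we show that, on closed
streamlines away from the walls, the solution is nearly a function of
$\psi$. This function drops by the factor $e^{-L^2/8}$ between the
centre and the edge of the cell. In Section~\ref{capture} we show that
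the vorticity at the edge is, up to a power of $L$, the first moment of
the incoming vorticity divided by the circulation $\Gamma$. The proof
uses test functions, and no boundary layer expansion is needed. Matching
the two values gives $\Gamma e^{-L^2/8}\approx|a|/\Gamma$, which is
\eqref{law}. The fixed point argument is completed in
Section~\ref{strong}.

\section{The vorticity equation with a given drift}\label{linear}

Let $\cX$ be the space of continuous symmetric functions on $\bar S$
that vanish at infinity, with the supremum norm. Given $\omega\in\cX$,
let $\psi$ be the bounded solution of $-\Delta\psi=\omega$ that vanishes
on $\partial S$, and let $\uu=(\psi_y,-\psi_x)$. By scaling,
\begin{equation}\label{BS}
  \|\psi\|_\infty\le L^2\|\omega\|_\infty~,\qquad
  \|\nabla\psi\|_\infty\le CL\|\omega\|_\infty~.
\end{equation}
We introduce the operator $\cL$ and its formal adjoint,
\[
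  \cL w=\Delta w+\partial_y(yw)-\uu\cdot\nabla w~,\qquad
  \cL^*\zeta=\Delta\zeta-y\zeta_y+\uu\cdot\nabla\zeta~.
\]
Solutions of $\cL w=0$ are taken in $W^{2,p}_{\rm loc}$ for all
$p<\infty$. We refer to \cite{GT} for standard elliptic theory.

\begin{proposition}\label{Tprop}
Let $\kappa=n\pi/L<1$. For each $\omega\in\cX$ there is a unique
$w=T\omega\in\cX$ such that $\cL w=0$ in $S$, $w=0$ on $\partial S$, and
$w$ satisfies \eqref{up} with $a=1$. The map $T:\cX\to\cX$ is continuous
and sends bounded sets to relatively compact sets. If $n=1$, then
$T\omega>0$ in $S$ and $\|T\omega\|_\infty$ is bounded away from zero on
bounded sets.
\end{proposition}

\proof The zero order term of $\cL$ has the wrong sign for the usual
maximum principle. We use the following substitute, whose constant does
not depend on $\uu$. It is obtained by Talenti's level set method
\cite{Talenti}; see \cite{BKNR} for related bounds with incompressible
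drifts.

\begin{lemma}\label{max}
Let $U\subset S$ be open and bounded, and let $w$ be continuous on
$\bar U$. If $\cL w\ge0$ in $U$ and $w\le m$ on $\partial U$, where
$m\ge0$, then $w\le m\,e^{|U|/(4\pi)}$ in $U$.
\end{lemma}

\noindent{\bf Proof of Lemma~\ref{max}.} We may assume that $m>0$. For
$t>m$ let $\mu(t)=|\{w>t\}|$. We multiply $\cL w$ by $\min((w-t)_+,d)$,
where $d>0$, and integrate. The term containing $\uu$ vanishes, and we
get
\[
  \int_{t<w<t+d}|\nabla w|^2\le(t+d)\,d\,\mu(t)~.
\]
By the coarea formula and the isoperimetric inequality, the integral of
$|\nabla w|$ over the same set is at least $d\,(4\pi\mu(t+d))^{1/2}$. We
apply the Cauchy--Schwarz inequality and let $d\to0$. This gives
$-\mu'(t)\ge4\pi/t$ for almost all $t\in(m,\max w)$, and it remains to
integrate. \QED

The case $m=0$ is a comparison principle. By the Fredholm alternative,
the Dirichlet problem for $\cL$ is therefore uniquely solvable in every
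rectangle. Since $\cL1=1$, we also see that a solution of $\cL w=0$
which is at least $m\ge0$ on $\partial U$ is at least $m$ in $U$.

For large $y$ we use the approximate solution
\[
  \Theta(x,y)=y^{-\beta}\sin\bigl(\kappa(x+\psi/y)\bigr)~,
\]
which vanishes on $\partial S$.

\begin{lemma}\label{far}
There is a constant $C_0$, depending only on a lower bound for $\beta$,
with the following property. Let $K\ge1$, $R\ge C_0K$,
$1\le\lambda\le R/2$, and assume that
$|\psi|+|\nabla\psi|+|\Delta\psi|\le K$ for $y\ge R$. If $\cL w=0$ for
$R<y<R'$, $w=0$ on $\partial S$, and $w=\Theta$ for $y=R'$, then for
$R\le y\le R'$
\begin{equation}\label{farbd}
  |w-\Theta|\le C_0Ky^{-\beta-1}
  +\Bigl(\max_{y=R}|w|+R^{-\beta}\Bigr)e^{-\lambda(y-R)}~.
\end{equation}
\end{lemma}

\noindent{\bf Proof of Lemma~\ref{far}.} The phase $\xi=x+\psi/y$
satisfies $\nabla\xi=(1,0)+O(K/y)$, $\Delta\xi=O(K/y)$, and
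\[
  y\xi_y-\uu\cdot\nabla\xi=-\psi/y+v\psi/y^2=O(K/y)~.
\]
As $1-\beta-\kappa^2=0$, it follows that
$|\cL\Theta|\le CKy^{-\beta-1}$. If $C_0$ is large, we also have for
$y\ge R$
\begin{equation}\label{super}
  \cL e^{-\lambda y}\le0~,\qquad
  \cL y^{-q}\le-\tfrac12(q-1)y^{-q}\quad\hbox{for }
  q\in\{1+\beta/2,\,1+\beta\}~.
\end{equation}
So \eqref{farbd} follows by comparison. \QED

We now construct $T\omega$. Fix $K$ and $R$ as in Lemma~\ref{far}, with
$\lambda=L$. By \eqref{BS} they can be chosen uniformly for bounded
$\omega$. For $R'>2R$, solve $\cL w=0$ in $S\cap\{|y|<R'\}$ with
symmetric boundary data, equal to $\Theta$ for $y=R'$ and to zero on
$\partial S$. The solution is symmetric. If $N=\max_{y=R}|w|$, then
\eqref{farbd} and Lemma~\ref{max} in $\{|y|<2R\}$ give
\[
  N\le\max_{|y|\le2R}|w|\le e^{LR/\pi}\bigl(C+(N+1)e^{-LR}\bigr)~.
\]
Hence $w$ is bounded independently of $R'$. A subsequence converges as
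$R'\to\infty$ to a solution $T\omega$. This limit satisfies
\eqref{farbd} for all $y\ge R$, for every admissible choice of
$K,R,\lambda$.

The difference $w$ of two solutions is $O(|y|^{-\beta-1})$. Comparing it
with $Ce^{-Ly}$ plus an arbitrarily small multiple of $y^{-1-\beta/2}$,
we find from \eqref{super} that $|w|\le Ce^{-L|y|}$. Lemma~\ref{max} in
$\{|y|<R'\}$ then gives $|w|\le Ce^{LR'/(2\pi)-LR'}$, so $w=0$.
Compactness follows from \eqref{farbd} and local elliptic estimates, and
continuity follows from compactness and uniqueness. If $n=1$, then
$\Theta\ge0$ for large $y$, because $\xi$ increases from $0$ to $L$. So
$T\omega\ge0$, and $T\omega>0$ by the strong maximum principle. The
lower bound on the norm is again a consequence of \eqref{farbd}. \QED

If $\omega=aT\omega$ for some $a\in\R$, then $\omega$ satisfies
\eqref{NS}, \eqref{BC}, \eqref{up}. Its odd periodic extension solves
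\eqref{NS} in $\R^2$, and is smooth by elliptic regularity.

\section{Existence of periodic vortices}\label{existence}

We are now in a position to prove Theorem~\ref{thm1}. Let $L>\pi$ and
$n=1$. By Proposition~\ref{Tprop}, the map
\[
  \omega\mapsto\omega_{\max}\,T\omega/\|T\omega\|_\infty
\]
is continuous and compact from the closed convex set
$\{\omega\in\cX\,|\,0\le\omega\le\omega_{\max}\}$ into itself. It has a
fixed point by Schauder's theorem. This is the required solution, with
$a=\omega_{\max}/\|T\omega\|_\infty$.

Next let $L\le\pi$, and let $\omega$ be a solution that vanishes at
infinity. For a smooth compactly supported weight $\varrho(y)\ge0$,
Poincar\'e's inequality in $x$ and \eqref{NS} give
\[
  \int\omega^2\varrho\le\int|\nabla\omega|^2\varrho
  =\frac12\int\omega^2\,(\varrho''-y\varrho'+\varrho+v\varrho')~.
\]
Take $\varrho=q(y)\chi(y/R)$, where $\chi$ is a cut-off function equal
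to one on $[-1,1]$ and $q=(1+\eta\sqrt{1+y^2})^{-1}$, $0<\eta<1$. We
have $-yq'\le q-q^2$ and $|q'|+|q''|\le C\eta q^2$. Since $v$ is
bounded, we obtain
\[
  (1-C\eta)\int\omega^2q^2\chi(y/R)\le C_\eta\sup_{|y|\ge R}\omega^2~.
\]
Choosing $\eta$ small and letting $R\to\infty$, we conclude that
$\omega=0$. \QED

\section{Structure of the vortex core}\label{core}

The rest of the paper is devoted to Theorem~\ref{thm2}. In this section
we describe the solutions of $\cL w=0$ on the closed streamlines of a
strong, nearly Gaussian vortex.

We fix $\epsilon$, then a small $\delta>0$, and finally take $L$ large
depending on both. The constants $C,c$, and those implied by $O(\cdot)$
and $\asymp$, depend only on $\epsilon$. The symbol $o(1)$ refers to
$L\to\infty$ with $\delta$ fixed, while $o_\delta(1)$ is a quantity that
becomes arbitrarily small when $\delta$ is small and $L$ is then large.
We write $P$ for any bound of the form $C_\delta L^C$. All estimates are
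uniform in $n$, in $a$, and in the vorticity $\omega\in\cK$ defined
below. Let
\[
  k=\pi/L~,\qquad\sigma=\sin kx~,\qquad Y=k^{-1}\log\Gamma_*~.
\]
By \eqref{law}, $\log\Gamma_*=(L^2+8\log|a|)/16+O(\log L)$. Therefore
\begin{equation}\label{sizes}
\begin{split}
  &\epsilon L^2/3\le\log\Gamma_*\le L^2/15~,\qquad Y\asymp L^3~,\\
  &\Gamma_*^2=(1+o(1))\,8\pi|a|L\kappa^{-1}Y^{1+\kappa^2}e^{L^2/8}~.
\end{split}
\end{equation}
In particular, any negative power of $\Gamma_*$ absorbs a factor $P$.

The Green function of $S$ with pole at $p_0$ is
\[
  g=\frac1{4\pi}\log\frac{\cosh ky+\sigma}{\cosh ky-\sigma}~.
\]
Fix an absolute constant $c_0>0$ so small that
$\int_S\min(g,2c_0)\le L^2/100$, and let $D$ be the convex set
$\{g>c_0\}$. To $\omega\in\cX$ we associate the core circulation
$\Gamma=\int_D\omega$ and the function
$\rho=\Gamma^{-1}\omega\mathbf{1}_D-G$ on $\R^2$. Let $\cK$ be the set
of all $\omega\in\cX$ such that
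\begin{equation}\label{Kdef}
\begin{split}
  &\Gamma_*/2\le\Gamma\le2\Gamma_*~,\qquad
  |\omega|\le\delta\ \hbox{ in }S\setminus D~,\\
  &\|r\rho\|_{L^2}\le\delta~,\qquad|\rho|\le K_1\delta e^{-r}~.
\end{split}
\end{equation}
The absolute constant $K_1$ is chosen in Lemma~\ref{contract}. The set
$\cK$ is nonempty, closed, bounded and convex.

Given $\omega\in\cK$, we put $\phi=\psi/\Gamma$ and split
$\psi=\Gamma\phi_0+\psi_1$, where the two terms are generated by
$\omega\mathbf{1}_D$ and $\omega\mathbf{1}_{S\setminus D}$. By
\eqref{BS} and the log-Lipschitz continuity of $\nabla\psi_1$,
\begin{equation}\label{psi1}
  |\psi_1|\le\delta L^2~,\qquad|\nabla\psi_1|\le C\delta L~,\qquad
  |\partial_y\psi_1|\le C\delta L\,\sigma\log(e/\sigma)~.
\end{equation}
Let $\phi_G$, $\phi_\rho$ be the logarithmic potentials of $G$, $\rho$
in $\R^2$, so that $\phi_G'(r)=-(1-e^{-r^2/4})/(2\pi r)$. Finally let
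$R_\delta=\log(1/\delta)$.

\begin{lemma}\label{geom}~\\
i) Where $g\le c_0/2$, the function $\phi_0$ is harmonic, and
\begin{gather*}
  \phi_0=(1+O(k))g\asymp\sigma e^{-k|y|}~,\qquad
  |\nabla\phi_0|\asymp ke^{-k|y|}~,\\
  |\partial_y\phi_0|\le Ck\phi_0~,\qquad
  -y\,\partial_y\phi_0\ge(k|y|/2-1)\phi_0~.
\end{gather*}
ii) Where $g\ge c_0/2$ and $r\ge R_\delta/2$, we have $\phi=g+O(1/r)$
and $|\nabla\phi|\asymp1/r$.\\
iii) Where $r\le2R_\delta$, we have
$\nabla\phi=\nabla\phi_G+\nabla\phi_\rho+o(1)$ and
\[
  |\nabla\phi-\nabla\phi_G|\le\delta_1|\phi_G'(\max(r,\delta))|~,\qquad
  \delta_1=C\delta R_\delta~.
\]
\end{lemma}

\proof The function $\phi_0$ is the Green potential of $G+\rho$, which
is supported in $\bar D$, has integral one, and is bounded by $Ce^{-r}$.
Let $g(p,q)$ be the Green function of $S$. For $q\in D$, the function
$p\mapsto\nabla_qg(p,q)$ is harmonic outside $\bar D$ and vanishes on
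$\partial S$, and so is its $y$-derivative. By scaling and the maximum
principle, they are $O(kg)$ and $O(k^2g)$ in the region of i). The full
gradient is $O(k^2e^{-k|y|})$, by reflection and interior estimates. The
same three bounds then hold for $\phi_0-g$, and i) follows from the
formula for $g$.

Where $g\ge c_0/2$, the sum $g(p,q)+(2\pi)^{-1}\log(k|p-q|)$ is a smooth
function of $(kp,kq)$. This gives $\phi_0-g=O(1/r)$ and
$\nabla(\phi_0-g)=O(r^{-2})$ for $r\ge1$, hence ii), and it gives the
first claim in iii). Finally $\nabla\phi_\rho(p_0)=0$ by symmetry. So
$|\nabla\phi_\rho|\le C\delta r\log(e/r)$ for $r\le1$, while
$|\nabla\phi_\rho|\le C\delta/r$ for $r\ge1$. \QED

From i) and \eqref{psi1} we deduce that
\begin{equation}\label{grad}
  |\nabla\psi|\asymp k\Gamma e^{-k|y|}\ge c\psi/L
  \qquad\hbox{where } g\le c_0/2\hbox{ and }\psi\ge L^3~.
\end{equation}
Let $t_1=L^{-6}$, and let $t_0<t_0'$ be the values of $\phi$ at
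$p_0+(2\delta,0)$ and $p_0+(3\delta/2,0)$. The set $\{\psi\ge L^3\}$ is
compact in $S\cap\{|y|<Y\}$, and contains no critical point of $\phi$
with $r\ge\delta$. By iii), the level set $\{\phi=t_0'\}$ is a nearly
circular curve. Hence, for $L^3/\Gamma\le t\le t_0'$, the streamline
$\Sigma_t=\{\phi=t\}$ is a $C^1$ Jordan curve around $p_0$. We define
\[
  A(t)=|\{\phi>t\}|~,\qquad
  M(t)=\oint_{\Sigma_t}|\nabla\phi|=\frac1\Gamma\int_{\phi>t}\omega~,
  \qquad F(t)=\exp\int_{t_1}^t\frac{A}{M}~.
\]
For a solution $w$ of $\cL w=0$ we put
$m_w(t)=\oint_{\Sigma_t}w|\nabla\phi|$ and $b(w)=m_w(t_1)/M(t_1)$. If we
test the equation with a function of $\phi$ that is constant in the
core, the term containing $\uu$ drops out. By the coarea formula, the
result is
\begin{equation}\label{flux}
  m_w'(t)=\oint_{\Sigma_t}w\,\frac{\Delta\phi-y\phi_y}{|\nabla\phi|}~.
\end{equation}
The next statement is a quantitative form of averaging along closed
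streamlines \cite{Batchelor,RY}. It controls the {\em relative} error,
which we need because $w$ varies over many orders of magnitude.

\begin{proposition}\label{average}
If $w>0$ and $\cL w=0$ in $\{\phi>t_1/8\}$, then
\[
  w=b(w)F(\phi)\bigl(1+O(\Gamma^{-1/10})\bigr)\qquad\hbox{where }
  t_1/2\le\phi\le t_0~.
\]
\end{proposition}

\proof In the annulus $\{t_1/4\le\phi\le t_0'\}$, the quantities
$|\nabla\phi|$, $M$, $A$ and the length of $\Sigma_t$ lie between $1/P$
and $P$. Also $|y|\le P$ and $\|\nabla\phi\|_{C^{1/2}}\le P$. Let
$\ell=\log w$ and $\cB=\phi_y\partial_x-\phi_x\partial_y$. Then
\begin{equation}\label{logeq}
  \Gamma\cB\ell=\Delta\ell+|\nabla\ell|^2+y\ell_y+1~.
\end{equation}
As in Moser's proof of the Harnack inequality, we multiply by the square
of a cut-off function. If this is a function of $\phi$, the left-hand
side has zero integral, and we find
$\int_{\phi>t_1/6}|\nabla\ell|^2\le P$.

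Let $\ell_d$ be the mollification of $\ell$ at scale $d=\Gamma^{-2/3}$.
In the annulus we have $\|\ell-\ell_d\|_{L^2}\le Pd$ and, by
\eqref{logeq},
\[
  \|\cB\ell_d\|_{L^1}\le\|\cB\ell_d-(\cB\ell)_d\|_{L^1}
  +\|(\cB\ell)_d\|_{L^1}\le Pd^{1/2}+\frac{P}{d\,\Gamma}~.
\]
By the coarea formula, the left-hand side is the integral in $t$ of the
total variation of $\ell_d$ along $\Sigma_t$. For $f=\ell-\ell_d$ we use
the inequality
$\max_{\Sigma_t}f^2\le P\oint_{\Sigma_t}(f^2+|f||\nabla f|)$. If
$\Xi(t)$ denotes the oscillation of $\ell$ on $\Sigma_t$, we obtain
\begin{equation}\label{osc}
  \int_{t_1/4}^{t_0'}\Xi(t)\dd t\le P\Gamma^{-1/3}\le\Gamma^{-1/4}~.
\end{equation}

By the divergence theorem,
$\oint_{\Sigma_t}(\Delta\phi-y\phi_y)/|\nabla\phi|=M'+A$. Replacing $w$
in \eqref{flux} by its weighted mean $m_w/M$ therefore gives
\[
  \Bigl|\frac{\mathrm{d}}{\mathrm{d}t}\log\frac{m_w}{M}-\frac AM\Bigr|
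  \le P\min(1,\Xi)~.
\]
Hence $m_w/M=b(w)F\,(1+O(\Gamma^{-1/5}))$. This proves the claim on all
streamlines where $\Xi\le\Gamma^{-1/8}$. By \eqref{osc}, any $\Sigma_t$
with $t_1/2\le t\le t_0$ lies between two such streamlines whose levels
differ by at most $4\Gamma^{-1/8}$. The area between them is at most
$P\Gamma^{-1/8}$, and we conclude with Lemma~\ref{max} and the lower
bound noted after it. \QED

It remains to compute $F$. Let $\phi_*$ be the difference between
$\phi_\rho$ and its average over circles centred at $p_0$, and set
\[
  h(r)=\frac{r^2/4}{e^{r^2/4}-1}=-\frac{rG}{2\phi_G'}~,\qquad
  W=\frac{F(\min(\phi,t_0))}{4\pi F(t_0)}\quad\hbox{on }\{\phi\ge t_1\}~.
\]

\begin{proposition}\label{profile}~\\
i) $W=G+h\phi_*+O(\delta^{3/2}e^{-r})$ in $D$.\\
ii) $\log F(t_0)=L^2/8+o_\delta(1)$.\\
iii) $W\le e^{-L^2/10}$ outside $D$.
\end{proposition}

\proof i) Let $p$ be a point with $\phi(p)\le t_0$, at distance
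$r\le R_\delta$ from $p_0$. By Lemma~\ref{geom} iii), the streamline
through $p$ is a polar graph $\tilde r(\theta)$ with
$|\tilde r'|\le C\delta_1r$, along which $|\nabla\phi|$ is constant up to
a factor $1+O(\delta_1)$. In the Cauchy--Schwarz and isoperimetric
inequalities the defects are of second order, so
\[
  M|A'|=\oint|\nabla\phi|\oint|\nabla\phi|^{-1}
  =4\pi A\,(1+O(\delta_1^2))~.
\]
Using $A$ as a variable, this means that
\begin{equation}\label{dF}
  \frac{\mathrm{d}\log F}{\mathrm{d}A}=-\frac{A}{M|A'|}
  =-\frac{1+O(\delta_1^2)}{4\pi}~.
\end{equation}
Next, Taylor's formula gives
$\tilde r(\theta)=r+(\phi_\rho(p)-\phi_\rho(r,\theta))/\phi_G'(r)
+O(\delta_1^2r)$, and thus
\[
  A(\phi(p))=\pi r^2+2\pi r\,\phi_*(p)/\phi_G'(r)+O(\delta_1^2r^2)~.
\]
Since $A(t_0)=O(\delta^2)$, integration of \eqref{dF} yields
$W=G+h\phi_*+O(\delta_1^2R_\delta^4G)$ at $p$. Where $\phi\ge t_0$, both
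$W-G$ and $h\phi_*$ are $O(\delta^2)$. On the remaining streamlines that
meet $D$, Lemma~\ref{geom} ii) shows that $M|A'|\asymp A\asymp r^2$.
Hence $W\le Ce^{-cr^2}$ in $D$, and for $r\ge R_\delta$ each of $W$,
$G$, $h\phi_*$ is $O(\delta^{3/2}e^{-r})$.

\noindent ii) We write
\[
  \log F(t_0)=\int_{t_1}^{t_0}A\dd t+\int_{t_1}^{t_0}(1-M)\frac AM\dd t~.
\]
The first integral is
$\int_S(\phi-t_1)_++O(\delta^2)=\int_S\phi_0+O(\delta^2)$, because
$\int_S\min(\phi_0,2t_1)\le Ct_1L^2\log L$. By Green's formula,
\[
  \int_S\phi_0=\int(G+\rho)\,\frac{x(L-x)}2=\frac{L^2}8-1+O(\delta)~.
\]
In the second integral we have $1-M=e^{-A/(4\pi)}+O(\delta_1)$ for
$A\le R_\delta^2$. By \eqref{dF}, this range contributes
$1+o_\delta(1)$. On the other streamlines that meet $D$ we have
$|1-M|\le Ce^{-c\sqrt A}+P/\Gamma$ and
$|\mathrm{d}\log F/\mathrm{d}A|\le C$. On those that surround $D$ we
have $|1-M|\le P/\Gamma$. These two ranges contribute $o_\delta(1)$.

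\noindent iii) Outside $D$ we have $\phi\le2c_0$. Since $M=1+o(1)$ on
$[t_1,2c_0]$, Lemma~\ref{geom} and the choice of $c_0$ give
$\log F(2c_0)\le(1+o(1))\int_S\min(g,2c_0)\le L^2/50$. The claim now
follows from ii). \QED

\section{Capture of the incoming vorticity}\label{capture}

Our aim here is to determine the constant $b(T\omega)$. The incoming
fluid first feels the vortex near $|y|=Y$, where $\Gamma e^{-k|y|}$ is
of order one. It is then swept against a wall, where almost all of its
vorticity is destroyed. The following result measures what remains.

\begin{proposition}\label{capt}
Let $\omega\in\cK$ and $w=T\omega$. Then $|w|\le CY^{-\beta}$ where
$\phi\le t_1$, and $w=b(w)F(\phi)(1+o(1))$ where $t_1\le\phi\le t_0$.
Moreover,
\begin{equation}\label{bval}
  b(w)=(-1)^{n+1}\,\frac{2LY^{1+\kappa^2}}{\kappa\Gamma}\,
  (1+O(\delta))~.
\end{equation}
\end{proposition}

\proof Since $w$ may change sign, we introduce a majorant. Let
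$S_Y=S\cap\{|y|<Y+1\}$. Let $\Omega$ solve $\cL\Omega=0$ in $S_Y$ with
boundary values $|w|+Y^{-\beta}\sigma$, and let $N$ be the maximum of
these boundary values. Then $\Omega$ is symmetric and positive, and
$|w|\le\Omega$. We put $N_1=N+b(\Omega)$ and proceed through three
lemmas.

\begin{lemma}\label{barrier}
We have $\Omega\le CN_1$ in $S_Y\cap\{\psi\le\Gamma^{1/2}\}$.
\end{lemma}

\noindent{\bf Proof of Lemma~\ref{barrier}.} In
$U=S_Y\cap\{\phi_0<t_1\}$ let $s=-\log(\phi_0+\Gamma^{-2})$, so that
$5\log L\le s\le2\log\Gamma$. We claim that $\cL s^{-20}\le0$. Since
$\phi_0$ is harmonic, $\Delta s=|\nabla s|^2$. If $\uu_1$ denotes the
velocity associated with $\psi_1$, then
\[
  \frac{s^{21}}{20}\,\cL s^{-20}
  =-\Bigl(1-\frac{21}s\Bigr)|\nabla s|^2-ys_y+\uu_1\cdot\nabla s
  +\frac s{20}~.
\]
By Lemma~\ref{geom} i), we have $|s_x|\le Ck/(\sigma+\Gamma^{-2})$,
$|s_y|\le Ck$, and $s\ge-\log(\sigma+\Gamma^{-2})-C$. Thus \eqref{psi1}
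gives $|\uu_1\cdot\nabla s|\le C\delta s\le s/20$. If $\sigma\le L^{-3}$,
then $|\nabla s|^2\ge cL^4$, because $e^{k|y|}\le C\Gamma$; in addition
$s\le L^2$ and $ys_y\ge-1$. If $\sigma\ge L^{-3}$, then
$\Gamma^{-2}/\phi_0=o(1)$ and $s\le k|y|+3\log L+C$. This implies
$k|y|\ge s/3$ and $ys_y\ge s/7$. The claim follows in both cases.

Since $F=1+o(1)$ on $[t_1/2,2t_1]$, Proposition~\ref{average} gives
$\Omega\le2b(\Omega)$ on the curve $\{\phi_0=t_1\}$, where $s$ takes its
smallest value. By comparison,
$\Omega\le2b(\Omega)+N(2\log\Gamma/s)^{20}$ in $U$. Finally,
$s\ge\frac13\log\Gamma$ where $\psi\le\Gamma^{1/2}$. \QED

From now on $f$ stands for either $w$ or $\Omega$. We define
\[
  J_f(\tau)=\oint_{\psi=\tau}f|\nabla\psi|=\Gamma m_f(\tau/\Gamma)~,
  \qquad\tau_0=L^{10}~,\qquad\tau_1=\Gamma t_1~,\qquad
  \cJ=J_\Omega(\tau_1)~.
\]
Note that $J_f(\tau_1)=(1+o(1))\Gamma b(f)$. By \eqref{flux},
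\begin{equation}\label{Jprime}
  J_f'(\tau)=\oint_{\psi=\tau}f\,\frac{\Delta\psi-y\psi_y}{|\nabla\psi|}~.
\end{equation}

\begin{lemma}\label{const}
We have $J_\Omega\le2\cJ$ on $[\tau_0/2,2\tau_1]$, and
$|J_f-J_f(\tau_1)|\le C\cJ L^{-2}$ on $[\tau_0,\tau_1]$.
\end{lemma}

\noindent{\bf Proof of Lemma~\ref{const}.} We work in the region
$\tau_0/2\le\psi\le2\tau_1$, where \eqref{grad} holds and
$|\Delta\psi|\le1$. By Lemma~\ref{geom} i) and \eqref{psi1},
\[
  \Delta\psi-y\psi_y\ge-CL^4-C\psi\,\mathbf{1}_{|y|\le L}~.
\]
Hence $J_\Omega'\ge-C(L^6\tau^{-2}+L^2\tau\Gamma^{-2})J_\Omega$. The
coefficient has integral $o(1)$, so $J_\Omega\le2\cJ$ on
$[\tau_0/2,\tau_1]$. On $[\tau_1,2\tau_1]$ the same bound follows from
Proposition~\ref{average}.

Now take the test function $\zeta=-(x-L/2)\tanh(ky)\,\eta(\psi)$. Here
$0\le\eta\le1$ is supported in $[\tau_0/2,2\tau_1]$, equals one on
$[\tau_0,\tau_1]$, and satisfies $|\eta^{(j)}(\tau)|\le C\tau^{-j}$ for
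$j=1,2$. We have
\begin{align*}
  \uu\cdot\nabla\zeta&=\eta\,\bigl(-\psi_y\tanh ky
  +k(x-L/2)\,\psi_x\cosh^{-2}ky\bigr)\\
  &\ge\eta\,\bigl(\tfrac12|\psi_y|-CL-CL\Gamma^{-1}|\nabla\psi|^2\bigr)~,
\end{align*}
because $y\,\partial_y\phi_0\le0$ for $|y|\ge L$, and
$e^{-k|y|}\le CL|\nabla\psi|/\Gamma$. Using $|y|\le CL^3$ and
$1\le CL|\nabla\psi|/\psi$, we also find
$|\Delta\zeta-y\zeta_y|\le CL^5|\nabla\psi|^2/\psi^2$. As
$\int\Omega\,\cL^*\zeta=0$, the coarea formula gives
\[
  \int\Omega\,\eta\,|\psi_y|\le C\int_{\tau_0/2}^{2\tau_1}
  \Bigl(\frac{L^5}{\tau^2}+\frac L\Gamma\Bigr)J_\Omega\dd\tau
  \le C\cJ L^{-5}~.
\]
In the same way $\int\Omega\,\eta\le C\cJ L^2/\tau_0$. By
\eqref{Jprime}, the variation of $J_f$ on $[\tau_0,\tau_1]$ is at most
$\int\Omega\,\eta\,(1+Y|\psi_y|)\le C\cJ L^{-2}$. \QED

Fix a smooth even function $\vartheta(y)$, equal to one for $|y|\le Y$,
which decreases to zero on $[Y,Y+\frac12]$ with bounded derivatives. We
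denote by $\bar f(x)=-\int_Y^{Y+1}\vartheta'f\dd y$ the corresponding
average of $f$.

\begin{lemma}\label{moment}
With $E=N_1L^6\log L+\cJ L^{-2}$, we have
\begin{equation}\label{mom}
  J_f(\tau_1)=2Y^2\int_0^Lx\bar f(x)\dd x+O(E)~.
\end{equation}
\end{lemma}

\noindent{\bf Proof of Lemma~\ref{moment}.} Let
$V=S_Y\cap\{\psi<3\tau_0\}$, and let $V'$ be the part of $V$ where
$|y|<Y-30k^{-1}\log L$. In $V$ we have $\Omega\le CN_1$,
$|\psi_y|\le CL^9$, and $\sigma\le C\tau_0e^{-k(Y-|y|)}$. Therefore
\begin{equation}\label{areas}
  |V|\le CL^2\log L~,\qquad|V'|\le CL^{-18}~.
\end{equation}
On the support of $\vartheta'$ we have $|\psi|\le CL^2$ and
$|\nabla\psi|\le CL$.

Let $H$ be smooth and concave, with $H(\tau)=\tau$ for $\tau\le\tau_0$,
$H'(\tau)=0$ for $\tau\ge2\tau_0$, and $|H^{(j)}|\le C\tau_0^{1-j}$ for
$j=2,3$. We first test $\cL f=0$ with $H(\psi)\vartheta$, which vanishes
on $\partial S$. The terms containing $\Delta\psi$ or a derivative of
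$\vartheta$ are $O(N_1L^6)$. The term containing $H''$ is
$\int H''J_f\dd\tau=-J_f(\tau_1)+O(\cJ L^{-2})$, by Lemma~\ref{const}.
Thus
\begin{equation}\label{id1}
  J_f(\tau_1)=-\int fH'(\psi)\,\vartheta\,y\psi_y+O(E)~.
\end{equation}
If we replace $H$ by a function equal to $\tau^2$ for $\tau\le2\tau_0$
and constant for $\tau\ge3\tau_0$, we obtain in the same way the rough
bound
\begin{equation}\label{rough}
  \int_{\psi\le2\tau_0}\Omega\,\vartheta\,|\nabla\psi|^2\le P(N_1+\cJ)~.
\end{equation}

To evaluate the integral in \eqref{id1}, let $\vartheta_+$ be the
product of $\vartheta$ and a cut-off function that rises from $0$ to $1$
on $[Y/2,Y/2+1]$. We test $\cL f=0$ with $Z(x)H'(\psi)\vartheta_+(y)$,
where $Z\in C^2$, $Z(0)=0$, $|Z|\le L$ and $|Z'|\le3L^2$. There are three
kinds of cut-off terms.
\begin{itemize}
\item Those containing $H''$ or $H'''$ are supported in
$\{\tau_0\le\psi\le2\tau_0\}$ and bounded by
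$CL^5|\nabla\psi|^2/\tau_0^2$. They contribute $O(\cJ L^{-5})$.
\item Those near $y=Y/2$ are bounded by $P\Gamma^{-1/2}|\nabla\psi|^2$,
since $|\nabla\psi|\asymp k\Gamma^{1/2}$ there. They contribute
$O(EL^{-3})$, by \eqref{rough}.
\item Those near $y=Y$ add up to $-YZ\vartheta'+O(L^2)$.
\end{itemize}
With $Q_f=-\int\vartheta_+(y)f_x(L,y)\dd y$, the result is
\begin{equation}\label{id2}
  Z(L)Q_f=\int f\,(Z''+\psi_yZ')H'(\psi)\vartheta_+
  +Y\int_0^LZ\bar f\dd x+O(EL^{-3})~.
\end{equation}

We use \eqref{id2} twice. First take $f=\Omega$ and
$Z=L\,(1-L(L-x))_+^3$. On the support of $\vartheta_+$ we have
$\partial_y\phi_0\le0$, hence $\psi_y\le CL$ and
$Z''+\psi_yZ'\le CL^3$. By \eqref{areas}, the support of $Z$ meets $V$
in a set of area $O(\log L)$. So $LQ_\Omega\le CEL^{-3}$. Since
$|w|\le\Omega$ and both vanish on $\partial S$, we also have
$|Q_w|\le Q_\Omega$. Next take $Z=x$. We obtain
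\begin{equation}\label{id3}
  -\int f\psi_yH'(\psi)\vartheta_+=Y\int_0^Lx\bar f\dd x+O(EL^{-3})~.
\end{equation}
As $|\psi_y|\le-\psi_y+CL$ on the support of $\vartheta_+$, the case
$f=\Omega$ shows that
\begin{equation}\label{cross}
  \int\Omega\,|\psi_y|H'(\psi)\vartheta_+\le C(N_1L^5+EL^{-3})~.
\end{equation}
By symmetry, the integral in \eqref{id1} is twice the integral over
$\{y>0\}$. By \eqref{areas}, the contributions of $V'$ to \eqref{id1}
and \eqref{id3} are $O(N_1L^{-6})$. In the rest of $V\cap\{y>0\}$ we have
$\vartheta=\vartheta_+$ and $y=Y+O(L\log L)$. Thus \eqref{mom} follows
from \eqref{id1}, \eqref{id3} and \eqref{cross}. \QED

We can now finish the proof of Proposition~\ref{capt}. For $f=\Omega$,
the identity \eqref{mom} gives $\cJ\le CN_1L^8+C\cJ L^{-2}$, where
$N_1\le N+2\cJ/\Gamma$. Therefore
\begin{equation}\label{close}
  \cJ\le CNL^8~,\qquad N_1\le2N~,\qquad E\le CNL^6\log L~.
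\end{equation}
On both boundary curves of the annulus $\{\Gamma^{1/2}<\psi<\tau_1\}$ we
have $\Omega<C_1N$ for some constant $C_1\ge1$. By \eqref{grad} and
Lemma~\ref{const}, the integral of $\Omega$ over this annulus is at most
$CL^2\cJ\Gamma^{-1/2}\le N$. The subset where $\Omega>C_1N$ thus has
area at most one. Applying Lemma~\ref{max} to it, and using
Lemma~\ref{barrier}, we conclude that
\begin{equation}\label{supout}
  |w|\le\Omega\le CN\qquad\hbox{in }S_Y\cap\{\phi\le t_1\}~.
\end{equation}

By Lemma~\ref{geom} i) and \eqref{psi1}, we may use \eqref{farbd} with
$R=Y-L$, $K=2\delta L^2$ and $\lambda=1$. In view of \eqref{supout},
\[
  |w-\Theta|\le C\delta L^2y^{-\beta-1}+C(N+Y^{-\beta})e^{-L}
  \qquad\hbox{for } y\ge Y~.
\]
Taking $y=Y+1$ we get $N\le CY^{-\beta}$. This proves the first
assertion of the proposition. It also shows that
$\bar w=Y^{-\beta}(\sin\kappa x+O(\delta/L))$, so that
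\[
  \int_0^Lx\bar w\dd x=(-1)^{n+1}Y^{-\beta}\,\frac L\kappa\,
  (1+O(\delta))~.
\]
The main term in \eqref{mom} is therefore at least $cY^{-\beta}L^7$ in
absolute value, and it dominates $E$ by \eqref{close}. Since
$2-\beta=1+\kappa^2$, we obtain \eqref{bval}, and also
$b(\Omega)\le CL|b(w)|$. Finally we apply Proposition~\ref{average} to
the positive solutions $\Omega$ and $2\Omega+w$. As $b$ is linear, this
gives $w=b(w)F(\phi)(1+O(L\Gamma^{-1/10}))$ for $t_1\le\phi\le t_0$. \QED

\section{Existence of concentrated vortices}\label{strong}

In this last section we combine the preceding estimates to prove
Theorem~\ref{thm2}. By Proposition~\ref{profile}, the map $T$ acts on
the shape of the core approximately as $\rho\mapsto h\phi_*$. The
function $h$ appears in the analysis of strained vortices in
\cite{MKO}, and the inequality $h<4/r^2$ was used in \cite{GW} to solve
the corresponding equation for the second angular mode. We need the
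following form of that inequality.

\begin{lemma}\label{contract}
There is an absolute constant $K_1>1$ such that, for every symmetric
$\rho=O(e^{-r})$,
\[
  \|rh\phi_*\|_{L^2}\le\tfrac45\|r\rho\|_{L^2}~,\qquad
  |h\phi_*|\le(K_1-1)\|r\rho\|_{L^2}\,e^{-r}~.
\]
\end{lemma}

\proof We use the variables $(\log r,\theta)$ on a cylinder, and denote
by $\|\cdot\|$ the $L^2$ norm there, so that
$\|r^2\rho\|=\|r\rho\|_{L^2}$. The function $\phi_*$ is bounded, and its
Laplacian on the cylinder is the non-radial part of $-r^2\rho$. By
symmetry it contains only angular modes $e^{ij\theta}$ with $|j|\ge2$.
Hence $\|\phi_*\|\le\frac14\|r^2\rho\|$, and
$\|\phi_*\|_\infty\le C\|r^2\rho\|$ by the embedding of $H^2$ into
$L^\infty$. With $\tau=r^2/4$ we have
\[
  \frac4{r^2h}=\frac{e^\tau-1}{\tau^2}\ge\frac1\tau+\frac12+\frac\tau6
  \ge\frac12+\frac2{\sqrt6}>\frac54~.
\]
This gives the first bound. The second follows from $h\le Ce^{-r}$. \QED

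\begin{proposition}\label{fixed}
If $\delta$ is small and $L$ is large, there exists $\omega\in\cK$ such
that $\omega=aT\omega$ and $\Gamma=\Gamma_*(1+o_\delta(1))$.
\end{proposition}

\proof Let $\omega\in\cK$ and $\tilde\omega=aT\omega$. By \eqref{bval}
and the sign condition on $a$, we have $b(\tilde\omega)>0$. We use
Proposition~\ref{capt} where $t_1\le\phi\le t_0$. In the set
$\{\phi>t_0\}$, which has area $O(\delta^2)$, we use Lemma~\ref{max} and
the corresponding lower bound. This gives
\[
  \tilde\omega=\hat\Gamma\,W\,(1+O(\delta^2))\quad\hbox{where }
  \phi\ge t_1~,\qquad\hat\Gamma=4\pi F(t_0)\,b(\tilde\omega)~.
\]
By \eqref{bval}, Proposition~\ref{profile} ii) and \eqref{sizes},
\begin{equation}\label{hat}
  \hat\Gamma=\frac{\Gamma_*^2}{\Gamma}\,(1+o_\delta(1))~.
\end{equation}
The function $h\phi_*$ has zero integral. So
Proposition~\ref{profile} i) shows that
$\tilde\Gamma=\int_D\tilde\omega$ equals
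$\hat\Gamma(1+O(\delta^{3/2}))$, and that
\begin{equation}\label{newshape}
  \tilde\Gamma^{-1}\tilde\omega\mathbf{1}_D-G
  =h\phi_*+O(\delta^{3/2}e^{-r})\qquad\hbox{in }\R^2~.
\end{equation}

Because of \eqref{hat}, the map $aT$ does not bring the circulation
closer to $\Gamma_*$. We therefore consider
\[
  \Phi(\omega)=(\Gamma/\tilde\Gamma)^{1/2}\,\tilde\omega~,
\]
and check the conditions \eqref{Kdef}. The core circulation of
$\Phi(\omega)$ is
$(\Gamma\tilde\Gamma)^{1/2}=\Gamma_*(1+o_\delta(1))$. The two conditions
on $\rho$ follow from \eqref{newshape} and Lemma~\ref{contract} when
$\delta$ is small. Outside $D$, Propositions~\ref{profile} iii)
and~\ref{capt} give
\[
  |\Phi(\omega)|\le C\bigl(\Gamma_*e^{-L^2/10}+|a|Y^{-\beta}\bigr)=o(1)~,
\]
by \eqref{sizes} and because $\beta\ge\epsilon$. Thus $\Phi$ maps $\cK$
into itself. It is continuous and compact by Proposition~\ref{Tprop}, so
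it has a fixed point $\omega$. Integrating $\omega=\Phi(\omega)$ over
$D$ we find $\Gamma=\tilde\Gamma$. Hence $\omega=aT\omega$ and
$\Gamma=\Gamma_*(1+o_\delta(1))$. \QED

The fixed point solves \eqref{NS}, \eqref{BC}, \eqref{up}, and by
\eqref{Kdef} it satisfies $\sup_S|\omega/\Gamma_*-G|=o_\delta(1)$.
Theorem~\ref{thm2} follows if we choose $\delta$ small and then $L_0$
large. \QED

We end with some comments on these solutions and on what is left open.

\medskip\noindent{\bf a)} The exponent $L^2/8$ is the maximum of the
torsion function $x(L-x)/2$ of the strip. The circulation grows with
half of this exponent, because a stronger vortex presses the incoming
fluid closer to the walls, as the factor $1/\Gamma$ in \eqref{bval}
shows.

\medskip\noindent{\bf b)} By \eqref{mom}, a positive vortex responds to
the moment $\int x\,\omega\dd x$ of the vorticity arriving from above,
and not to its integral. This is why a supply with zero mean can
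maintain it, as in Corollary~\ref{cor} ii).

\medskip\noindent{\bf c)} Theorem~\ref{thm1} prescribes the peak
vorticity. For a fixed $L>\pi$, we have not shown that every amplitude
$a>0$ is attained. We also make no claim about the stability of these
flows, or about their uniqueness among positive solutions. The walls in
\eqref{BC} are free-slip, and a theory of the cross-slot experiment
would have to include no-slip walls.

\end{document}
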